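# Matroid Intersection with $n^{1+o(1)}r^{5/8}$ Independence Queries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two matroids on $n$ elements, we find a largest common independent set, of size $r$, with $n^{1+o(1)}r^{5/8}$ independence queries. The best previous bound was $\tilde O(nr^{3/4})$ (Blikstad, 2021), so the worst-case exponent drops from $7/4$ to $13/8$. The proof combines a $(1-\varepsilon)$-approximation using $\tilde O(n/\varepsilon^{3/2})$ queries with an augmenting-path algorithm using $n^{1+o(1)}r^{1/4}$ queries. Both reuse exchange information, in a way that resembles the edge-recycling idea that Terao introduced for matroid partition. We also improve the best deterministic bound from $\tilde O(nr^{5/6})$ to $\tilde O(nr^{3/4})$.

## 1. Introduction

In matroid intersection we are given independence oracles for matroids $M_1,M_2$ on an $n$-element set $V$. We seek a common independent set of maximum size $r$. We count only oracle queries, and $\tilde O$ hides factors polylogarithmic in $n$.

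Cunningham's $O(nr^{3/2})$ bound [Cun86] was improved to $\tilde O(nr)$ in [CLSSW19, Ngu19], and the quadratic barrier was broken in [BBMN21]. Blikstad's $\tilde O(nr^{3/4})$ bound [Bli21] has stood since 2021; see [EN26] for a recent account.

| Task | Best previous bound | This paper |
|---|---|---|
| Exact, randomized | $\tilde O(nr^{3/4})$ [Bli21] | $n^{1+o(1)}r^{5/8}$ |
| Exact, deterministic | $\tilde O(nr^{5/6})$ [Bli21] | $\tilde O(nr^{3/4})$ |
| One augmentation, randomized | $\tilde O(n\sqrt r)$ [BBMN21] | $n^{1+o(1)}r^{1/4}$ |
| One augmentation, deterministic | $\tilde O(nr^{2/3})$ [BBMN21] | $\tilde O(n\sqrt r)$ |

**Theorem 1.** Matroid intersection can be solved with $n^{1+o(1)}r^{5/8}$ independence queries with high probability, and with $\tilde O(nr^{3/4})$ queries deterministically.

**Theorem 2.** For every $\varepsilon\in(0,1)$, a common independent set of size at least $(1-\varepsilon)r$ can be found with $\tilde O(n/\varepsilon^{3/2})$ queries, with high probability.

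**Theorem 3.** Given a common independent set, one can find a larger one or determine that none exists with $n^{1+o(1)}r^{1/4}$ queries, with high probability. Deterministically, $\tilde O(n\sqrt r)$ queries suffice.

The previous approximation bounds were $\tilde O(n\sqrt r/\varepsilon)$ [Bli21], $\tilde O(n/\varepsilon+r^{3/2}/\varepsilon^3)$ [Qua24], $O(n^2/(r\varepsilon^2))$ and $\tilde O(n/\varepsilon+r/\varepsilon^5)$ [BT25], and $\tilde O(n/\varepsilon^2)$ [HK26]. When $r=\Theta(n)$, these would give only $\tilde O(n^{5/3})$ for the exact problem even if each augmentation cost $O(n)$. So Theorem 1 needs both of the other theorems.

**Method.** Terao's *edge recycling* [Ter23] keeps exchange information from one search to the next, and uses binary search only where that information may have become stale. Our algorithms resemble it in two places.

- In Section 3 we maintain many bases of one matroid, as in matroid partition. Our exchanges never invalidate a span relation that we have verified. Each such relation is reused later, and is also passed on to other elements.
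- In Section 6 each element of the current solution keeps one known exchange arc into each of several small groups. Only arcs whose endpoint has been used up are searched for again.

Section 4 uses the first tool inside a first-order method, and Section 5 rounds the result. Borrowed ideas are credited where they are used.

## 2. Preliminaries

Assume that $n$ is large and that neither matroid has loops. A greedy maximal common independent set has size $\hat r\in[r/2,r]$. We truncate both matroids to rank at most $2\hat r$.

Let $\Lambda=\lceil C\log n\rceil$ for a sufficiently large constant $C$. "With high probability" (w.h.p.) means failure probability at most $n^{-c}$ for any prescribed constant $c$. We write $P(M)$ for the base polytope. Functions of vectors act coordinatewise. Auxiliary symbols are local to each section.

For a common independent set $S$, call the elements of $S$ *rows* and the other elements *columns*. The *exchange graph* has an arc $u\to v$ if $S-u+v$ is independent in $M_1$, and an arc $v\to u$ if it is independent in $M_2$, where $u$ is a row and $v$ is a column. A column $v$ is a *source* if $S+v$ is independent in $M_1$, and a *sink* if $S+v$ is independent in $M_2$.

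We use four known facts.

**(F1)** [CLSSW19, Ngu19] Let $I$ be independent, $e\notin I$ and $\emptyset\ne X\subseteq I$. Some $f\in X$ has $I+e-f$ independent if and only if $(I\setminus X)+e$ is independent. Hence $O(\log n)$ queries find the first such $f$ in any given order.

**(F2)** [Edm70] The intersection of two matroid independence polytopes is integral. In particular, if $x^i\in P(M_i)$, then some common independent set has size at least $\sum_e\min(x^1_e,x^2_e)$.

**(F3)** [Cun86, BBMN21] $S$ is maximum if and only if there is no source–sink path. Suppose such a path has no forward chord and contains no other source or sink. Then its symmetric difference with $S$ is a larger common independent set. If all source–sink paths have at least $\ell$ arcs, then $r-|S|=O(r/\ell)$.

**(F4)** [CLSSW19, Ngu19, BBMN21] Starting from any $S$, one can deterministically augment until all source–sink paths have at least $\ell$ arcs, using $\tilde O(n\ell+n(r-|S|))$ queries.

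**Proof of Theorem 1 from Theorems 2 and 3.** Apply Theorem 2 with $\varepsilon=\Theta(r^{-3/8})$, and then (F4) with $\ell=\Theta(r^{5/8})$. This costs $\tilde O(nr^{5/8})$. By (F3), $O(r^{3/8})$ augmentations remain, and each costs $n^{1+o(1)}r^{1/4}$.

For the deterministic bound, use the deterministic $\tilde O(n\sqrt r/\varepsilon)$-query approximation of [Bli21] with $\varepsilon=\Theta(r^{-1/4})$, and take $\ell=\Theta(r^{3/4})$. The remaining $O(r^{1/4})$ augmentations cost $\tilde O(n\sqrt r)$ each. ∎

## 3. Entropy-regularized optimization over one matroid

Let $M$ be loopless of rank at most $2\hat r$, and put $\alpha=\hat r/n$. For $x\in P(M)$ we always write $z=x+\alpha\mathbf 1$. Then $1/n\le\alpha\le z_e\le2$ and $\|z\|_1\le3\alpha n\le 3r$.

A *state* consists of a list of bases, whose average is $x$, and labels $\pi\in\mathbb R^V$. For a base $B$ define
$$\theta_B(e)=\max\{t: e\in\operatorname{span}\{f\in B:\pi_f\ge t\}\},\qquad v_B(e)=(\pi_e-\theta_B(e))_+ .$$
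If $e\in B$, then $\theta_B(e)=\pi_e$. Otherwise $\theta_B(e)$ is the least label of another element of the fundamental circuit of $e$, so (F1) computes it. The *violation* $v_B$ vanishes on $B$, and $B$ is a maximum-weight base for $\pi-v_B$.

Let $\rho\in[n^{-2},1]$ be a power of two. A state is *$\rho$-tight* if every $e$ satisfies
$$\max_B v_B(e)\le\rho,\qquad \operatorname{avg}_B v_B(e)\le\Lambda\rho^2,$$
where $B$ ranges over the list. Since each $B$ is optimal for $\pi-v_B$, a $\rho$-tight state satisfies
$$\langle\pi,x^*-x\rangle\le2r\Lambda\rho^2\qquad\text{for all }x^*\in P(M).\tag{1}$$

**Lemma 4 (comparison).** If two $\rho$-tight states satisfy $\ln z+\pi\le\ln z'+\pi'+\beta$ in every coordinate, then $\pi-\pi'\le\beta+4\Lambda\rho$ in every coordinate.

*Proof.* The function $f(p)=\max_Bp(B)$ satisfies $f(p\vee q)+f(p\wedge q)\le f(p)+f(q)$. This follows by integrating submodularity of rank over level sets.

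Let $B,B'$ be maximum-weight bases for $p,p'$. Take $q=p'+t\mathbf 1$ and $g=(p-q)_+$. Then $f(p\vee q)\ge f(q)+g(B')$ and $f(p\wedge q)\ge f(p)-g(B)$, so $g(B')\le g(B)$. Integrating against $\rho^{-2}e^{t/\rho}\,dt$ gives
$$\sum_{e\in B'}\exp\frac{p_e-p'_e}{\rho}\le\sum_{e\in B}\exp\frac{p_e-p'_e}{\rho}.$$

Draw $B,B'$ independently and uniformly from the two lists. Put $p=\pi-v_B$, $p'=\pi'-v_{B'}$ and $u=\pi-\pi'$. Then $p-p'$ equals $u-v_B$ on $B'$ and $u+v_{B'}$ on $B$. Tightness gives $\mathbb E\exp(-v_B(e)/\rho)\ge\exp(-\Lambda\rho)$ and $\mathbb E\exp(v_{B'}(e)/\rho)\le1+2\Lambda\rho$. Therefore
$$\sum_ex'_e\exp(u_e/\rho)\le \exp(3\Lambda\rho)\sum_ex_e\exp(u_e/\rho).$$
This remains true with $z',z$ in place of $x',x$. By hypothesis $z_e\le z'_e\exp(\beta-u_e)$. With $\bar u=u-\beta-3\Lambda\rho$ we obtain
$$\sum_ez'_e\exp(\bar u_e/\rho)\,\bigl(1-\exp(-\bar u_e)\bigr)\le0 .$$

Since $\rho\le1$, each term is at least $-z'_e$. So each term is at most $3\alpha n$. If $\bar u_e\ge\rho$, its term is at least $\alpha\rho\exp(\bar u_e/\rho)/2$. Hence $\bar u_e\le\rho\ln(6n/\rho)\le\Lambda\rho$. ∎

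For $c\in\mathbb R^V$, define the *residual* $a=c-\pi-\ln z$. A *$\rho$-solution* for $c$ is a $\rho$-tight state with $\|a\|_\infty\le\Lambda\rho$. By (1) its optimality error is quadratic in $\rho$, but its cost is only linear in $1/\rho$.

**Proposition 5.** For any $c$, a $\rho$-solution can be found w.h.p. with $\tilde O(n/\rho)$ queries.

*Proof.* Our $\rho$-solution has $L=\lceil1/\alpha\rceil/\rho$ bases, so $1/L\le\alpha\rho$ and $rL=O(n/\rho)$. For $\rho=1$, take $\pi=c$ and copies of a $c$-maximum base. It suffices to turn a $2\rho$-solution, with labels $\pi^\circ$, into a $\rho$-solution with $\tilde O(n/\rho)$ queries.

Duplicate every base, obtaining $B_0,\dots,B_{L-1}$. Lower all labels by $12\Lambda\rho$. Violations are unchanged, and now $10\Lambda\rho\le a_e\le14\Lambda\rho$. We then use two push–relabel operations (compare [FM12]).

- *Raise $e$:* add $\rho^2$ to $\pi_e$.
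- *Push $e$ into $B$*, allowed when $v_B(e)>0$: insert $e$ and remove a least-labelled element of its circuit. The *drop* of this push is $v_B(e)$.

Neither operation shrinks any set $\operatorname{span}\{f\in B_j:\pi_f\ge t\}$. So **every verified lower bound on a threshold $\theta_{B_j}(e)$ stays valid**. The violations of $e$ can increase only when $e$ is raised.

*Recycled checks.* For an integer $p$, let $t_p=\lfloor p/L\rfloor\rho/2$. Say that $e$ *passes check $p$* if $\theta_{B_{p\bmod L}}(e)\ge t_p$. The elements passing a given check form a flat, and this flat only grows.

Each element keeps a pointer $p_e$ such that it passes all checks up to $p_e$. Initially $p_e$ is the largest $p$ with $t_p\le\pi_e-2\rho$. Its *target* $q_e$ is the largest $p$ with $t_p\le\pi_e$, for the current label $\pi_e$. We also maintain a base $\hat B$ of maximum total pointer value.

While some residual exceeds $\rho$, choose $e$ with the largest residual and perform one *step*:

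1. If $e\notin\hat B$, let $p$ be the least pointer of another element of its circuit in $\hat B$, and set $p_e\leftarrow\min(p,q_e)$. This is valid by the flat property, and it does not decrease $p_e$.
2. If $p_e<q_e$, test check $p_e+1$, and push $e$ into the corresponding base if it fails. Increase $p_e$ by one, update $\hat B$ by at most one exchange, and end the step. The weight of $\hat B$ has increased by one.
3. Let $m$ be the number of times $e$ has been raised in this refinement. Go through the integers $i\ge0$ with $2^i\mid m$ and $2^i\le1/\rho$, in increasing order. For each, sample $2^i\Lambda$ bases from the list. If one has $v_B(e)\ge2^i\rho^2$, push $e$ into it and end the step.
4. Raise $e$.

A sample *errs* if it finds nothing although more than a $2^{-i}$ fraction of the bases qualify. This has probability at most $\exp(-\Lambda)$. The analysis below holds until the first error and bounds the number of steps by a polynomial in $n$. So w.h.p. there is no error.

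*Tightness.* Just before $e$ is raised, $p_e=q_e$, so all its violations are below $\rho/2$. Afterwards they are at most $\rho/2+\rho^2\le\rho$.

Fix $i$ with $2^i\le1/\rho$. One of the last $2^i$ raises of $e$ was immediately preceded by a sample at scale $i$ that found nothing. So at most a $2^{-i}$ fraction of the bases have $v_B(e)\ge2^{i+1}\rho^2$. Summing over $i$ bounds the average violation by $O(\rho^2\log(2/\rho))\le\Lambda\rho^2$.

Thus every element that has been raised satisfies the $\rho$-tightness bounds. The other elements keep their old bounds, so the state is always $2\rho$-tight.

*Residuals.* An operation lowers only $a_e$, and by at most $\rho$. So $a\ge0$ throughout.

At most one residual exceeds $14\Lambda\rho$ at any time, and adding that element to one more base would bring its residual back to at most $14\Lambda\rho$. This invariant is preserved because such an element is always the one chosen. Hence $a\le15\Lambda\rho$ throughout.

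*Labels.* Apply Lemma 4, with parameter $2\rho$, to the current state and the given $2\rho$-solution. Since $a\ge0$, it gives $\pi-\pi^\circ\le10\Lambda\rho$. So each label rises by at most $22\Lambda\rho$, which is at most $22\Lambda/\rho$ raises.

At termination $a\le\rho$, and Lemma 4 in the other direction gives $\pi^\circ-\pi\le11\Lambda\rho$. The labels were lowered by $12\Lambda\rho$, so every element has been raised. The final state is therefore a $\rho$-solution.

*Total drop.* Let $\pi^0,x^0$ be the values just after the labels were lowered. A push increases $\langle\pi,x\rangle$ by its drop divided by $L$. A raise of $e$ increases it by $\rho^2\tilde x_e$, where $\tilde x_e$ is the value of $x_e$ at that raise. So at any time
$$\frac1L\sum\text{drops}=\langle\pi^0,x-x^0\rangle+\rho^2\sum_{\text{raises}}(x_e-\tilde x_e).$$
The first term is at most $8r\Lambda\rho^2$ by (1).

For the second term, $a_e$ was at most $15\Lambda\rho$ at the raise, it is nonnegative now, and $\pi_e$ has only grown. So $\ln z_e\le\ln\tilde z_e+15\Lambda\rho$, which gives $x_e-\tilde x_e\le15\Lambda\rho z_e$. The second term is thus at most $22\Lambda\rho\cdot15\Lambda\rho\cdot3r$. The total drop is $O(\Lambda^2rL\rho^2)$.

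*Queries.* Each pointer increases by $O(\Lambda L)$ in total. So the weight of $\hat B$ increases by $O(\Lambda rL)$, which bounds the number of steps ending in item 2.

A step ending in item 3 at scale $i$ costs $\tilde O(2^i)$ queries and has drop at least $2^i\rho^2$. These steps cost $\tilde O(rL)$ in total.

A step ending in a raise costs $\tilde O(2^i)$, where $i$ is its largest scale. Summing over $m\le22\Lambda/\rho$ gives $\tilde O(1/\rho)$ per element. The total is $\tilde O(n/\rho)$. ∎

## 4. A fractional primal–dual solution

Write $x=(x^1,x^2)$, $w=(w^1,w^2)$ and $\langle w,x\rangle=\sum_i\langle w^i,x^i\rangle$. Let $f_i(p)$ be the maximum $p$-weight of a base of $M_i$.

**Proposition 6.** Let $M_1,M_2$ be loopless of rank at most $2\hat r$. Given any $w$ and $\eta\in[n^{-2},1]$, w.h.p. $\tilde O(n/\eta^{3/2})$ queries find $x^i\in P(M_i)$ and $y\in[-1,1]^V$ with
$$f_1(w^1-y)+f_2(w^2+y)\le\langle w,x\rangle-\|x^1-x^2\|_1+\eta r.\tag{2}$$

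*Proof.* We use Sherman's area-convex regularizer [She17], which was applied to bipartite matching in [AJJST22]. For $z^i\in P(M_i)+\alpha\mathbf 1$ and $y\in[-1,1]^V$, define
$$\psi(z,y)=\langle w,z\rangle-\langle y,z^1-z^2\rangle,\qquad H(z)=\sum_{i,e}(z^i_e\ln z^i_e-z^i_e),$$
$$R(z,y)=\sum_e(z^1_e+z^2_e)y_e^2+18H(z).$$
On this domain $|R|=O(r\log n)$. Also $R-H$ is jointly convex, because the Hessian of $zy^2+2z\ln z$ has positive diagonal and determinant $4-4y^2\ge0$.

We choose points $(z_t,y_t)$ in turn, so that each nearly maximizes
$$F_t(z,y)=\sum_{s\le t}\bigl[\psi(z,y_s)-\psi(z_s,y)\bigr]-R(z,y).$$
Since $F_t$ depends on $(z_t,y_t)$, this is a fixed-point problem.

*Finding the point.* Let $G=\sum_{s<t}(z_s^1-z_s^2)$ and $Y=\sum_{s<t}y_s$. Given $y$, compute $\rho$-solutions $(z^i,\pi^i)$ in $M_i$ for
$$c^1(y)=\tfrac1{18}(tw^1-Y-y-y^2),\qquad c^2(y)=\tfrac1{18}(tw^2+Y+y-y^2).$$
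Let $\Gamma(y)$ be the vector $(G+z^1-z^2)/(2z^1+2z^2)$, clipped to $[-1,1]$.

Consider calls with inputs $y,y'$, and put $\delta=\|y-y'\|_\infty$. Their vectors $c^i$ differ by at most $\delta/6$. Apply Lemma 4 in both directions with $\beta=\delta/6+2\Lambda\rho$. It follows that their vectors $\ln z^i$ differ by at most $2\beta+4\Lambda\rho=\delta/3+8\Lambda\rho$.

Where the quotient defining $\Gamma$ lies in $[-1,1]$, the absolute values of its derivatives in $\ln z^1_e$ and $\ln z^2_e$ sum to at most $3/2$. Hence
$$\|\Gamma(y)-\Gamma(y')\|_\infty\le\tfrac12\|y-y'\|_\infty+12\Lambda\rho .$$
After $O(\log n)$ iterations of $\Gamma$ we reach a call with $\|\Gamma(y)-y\|_\infty\le25\Lambda\rho$. Take $z_t$ and $\pi$ from this call, and set $y_t=\Gamma(y)$.

*Near-optimality.* By construction $y_t$ maximizes $F_t(z_t,\cdot)$. Moreover
$$\nabla_{z^i}F_t(z_t,y_t)=18\bigl(c^i(y_t)-\ln z_t^i\bigr)=18\pi^i+\xi^i,\qquad\|\xi^i\|_\infty\le93\Lambda\rho.$$
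We will choose $\rho$ with $93\Lambda\rho\le1$. Let $D_H$ be the Bregman divergence of $H$. Since $F_t+H$ is concave,
$$F_t(z,y)-F_t(z_t,y_t)\le18\langle\pi,z-z_t\rangle+\langle\xi,z-z_t\rangle-D_H(z,z_t).$$
The first term on the right is $O(r\Lambda\rho^2)$ by (1). Maximizing the other two over all positive $z$ gives
$$\sum_{i,e}z^i_{t,e}\bigl(\exp(\xi^i_e)-1-\xi^i_e\bigr)=O(r\Lambda^2\rho^2).$$

*Summation.* We have $F_t(z_t,y_t)=F_{t-1}(z_t,y_t)$, so $\max F_t\le\max F_{t-1}+O(r\Lambda^2\rho^2)$. Let $\bar z,\bar y$ be the averages of the first $T$ points. Then for all $z,y$,
$$\psi(z,\bar y)-\psi(\bar z,y)=\frac{F_T(z,y)+R(z,y)}T\le O\Bigl(\frac{r\log n}T+r\Lambda^2\rho^2\Bigr).$$
Choose $T=\Theta(\eta^{-1}\log n)$ and $\rho=\Theta(\sqrt\eta/\Lambda)$ so that this is at most $\eta r$. Maximizing over $z,y$ gives (2) for $\bar z-\alpha\mathbf 1$ and $\bar y$. The cost is $\tilde O(Tn/\rho)=\tilde O(n/\eta^{3/2})$. ∎

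## 5. Rounding: proof of Theorem 2

We use random weights to pass to faces of the two base polytopes on which the problem is almost a bipartite matching problem.

If $\varepsilon r=O(1)$, the exact $\tilde O(nr)$-query algorithm suffices. Otherwise let $\eta$ be a small constant times $\varepsilon/\log n$, so that $\eta\ge n^{-2}$.

Apply Proposition 6 with $w=0$. Bound the left side of (2) from below using two bases that contain an optimal solution. This gives $\sum_e\min(x^1_e,x^2_e)\ge r-\eta r/2$. Let $r'$ be the ceiling of this sum; then $r'\le r$ by (F2). Truncate both matroids to rank $r'$. They now have a common base.

### 5.1 Splitting random weights

Draw $\omega$ uniformly from $\{1,\dots,n^2\}^V$. We compute a weight splitting $\omega=w^1+w^2$ in the sense of [Fra81], by scaling. Define
$$\operatorname{loss}_w(x)=f_1(w^1)+f_2(w^2)-\langle w,x\rangle\ge0,\qquad\operatorname{def}(x)=\|x^1-x^2\|_1.$$

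Start with $w=(0,\omega)$ and $\lambda=n^2/\eta$. In each stage, apply Proposition 6 to $w/\lambda$, obtaining $x$ and $y$. Replace $w$ by $w'=(w^1-\lambda y,\,w^2+\lambda y)$, and halve $\lambda$.

Inequality (2) gives $\operatorname{loss}_{w'}(x)\le\lambda\eta r$. So each stage starts with a pair $x^\circ$ satisfying $\operatorname{loss}_w(x^\circ)\le2\lambda\eta r$. In the first stage, two copies of a common base serve as $x^\circ$.

The left side of (2) is at least $\langle w,x^\circ\rangle/\lambda-\operatorname{def}(x^\circ)$. Also $\langle w,x-x^\circ\rangle\le 2\lambda\eta r$. Hence $\operatorname{def}(x)\le\operatorname{def}(x^\circ)+3\eta r$. After $O(\log n)$ stages, the loss is below any prescribed inverse polynomial, and $\operatorname{def}(x)=O(\eta r\log n)$.

Draw one uniform $\tau\in[0,1)$ and replace $w$ by $(\lfloor w^1+\tau\rfloor,\lceil w^2-\tau\rceil)$. This is an integer splitting of $\omega$ with $\|w^1\|_\infty\le n^5$. Both roundings are monotone, so they preserve a greedy base. They are also unbiased, so the expected loss is unchanged. Thus w.h.p. the loss is at most $1/n$.

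Let $N_i$ be the matroid whose bases are the $w^i$-maximum bases of $M_i$. It is the direct sum, over $t$, of the minors $(M_i|\{w^i\ge t\})/\{w^i>t\}$.

Every other base of $M_i$ loses at least $1$. So such bases have total coefficient at most $1/n$ in convex decompositions of $x^1,x^2$. Replacing them with maximum bases changes the defect by at most $2$. By (F2), $N_1$ and $N_2$ have a common independent set of size at least $r'-k$, for a known integer
$$k=\Theta(\eta r\log n+1).$$

### 5.2 Isolation

For $Z\subseteq V$, let
$$Q_Z=\{x^2:\ x^i\in P(N_i)\text{ for }i=1,2,\ \ x^1=x^2\text{ outside }Z\}.$$
The next lemma is a variant of the isolation lemmas of [MVV87, NSV94]. It holds for all splittings at once, so it does not matter that our splitting depends on $\omega$.

**Lemma 7.** W.h.p. over $\omega$, every integer splitting with $\|w^1\|_\infty\le n^5$ and every $Z$ satisfy $\dim Q_Z=O(|Z|+1)$.

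*Proof.* Fix $Z$ and the values of $w^1$ on $Z$. Consider the polytope of pairs $x^i\in P(M_i)$ that agree outside $Z$. Give each matroid its own copy of $Z$, and make that copy free in the other matroid. This exhibits the polytope as a face of a matroid intersection polytope, so it is integral by (F2). On it,
$$\langle w,x\rangle=\langle\omega,x^2\rangle+\sum_{e\in Z}w^1_e(x^1_e-x^2_e).$$
If $Q_Z$ is nonempty, it is the projection to $x^2$ of the optimal face for this objective.

Suppose that projection has dimension at least $m$. Then its further projection to some set $T$ of $m$ coordinates is a full-dimensional $0/1$ polytope, which has volume at least $1/m!$.

Fix $T$ and the values of $\omega$ outside $T$. Optimal points $x,x'$ for two choices $\omega_T\ne\omega'_T$ satisfy $\langle\omega_T-\omega'_T,\ x^2_T-x'^2_T\rangle\ge0$. So the corresponding polytopes in $[0,1]^T$ have disjoint interiors. At most $m!$ choices of $\omega_T$ give a full-dimensional one.

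The probability of dimension at least $m$ is therefore at most $\binom nm m!\,n^{-2m}\le n^{-m}$. There are at most $n^{7j}$ choices of $Z$ and $w^1|_Z$ with $|Z|=j$. Take $m=7j+O(1)$ and apply a union bound. ∎

### 5.3 Peeling

Start with $K_i=N_i$, and repeat the following matroid analogue of Karp–Sipser leaf removal [KS81].

1. Delete every element that is a loop of either matroid.
2. If each matroid has at most $k$ coloops, stop.
3. Otherwise take the coloops of a matroid that has more than $k$. Choose a maximal subset $I$ of them that is independent in the other matroid. Add $I$ to the output and contract it in both matroids. Delete the rest of these coloops, which are now loops of the other matroid.

These reductions lose nothing. Indeed, if $S$ is optimal, then $I\cup S$ is independent in the matroid where $I$ consists of coloops. In the other matroid, $I$ extends within $I\cup S$ to an independent set of size at least $|S|$.

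Each execution of item 3 lowers one rank by more than $k$, so there are $O(1/\eta)$ passes.

Each pass costs $\tilde O(n)$ queries. To find the coloops, take a base and use (F1) to list the not yet seen elements of each fundamental circuit. The base elements never seen are the coloops. All operations decompose over the direct summands of $N_i$, and a query within one summand costs one query to $M_i$.

Let $U$ be the ground set when peeling stops.

**Lemma 8.** All but $O(k)$ elements of $U$ lie in connected components of size at most two in both $K_1$ and $K_2$.

*Proof.* Extend a maximum common independent set of $K_1,K_2$ to bases $A^i$ of $K_i$. Add the contracted elements and extend to bases $B^i$ of $N_i$. Then $B^i\cap U=A^i$, and $Z_0=B^1\triangle B^2$ has at most $2k$ elements. Replacing $A^i$ by another base of $K_i$ gives another base of $N_i$.

Form a digraph on $U$. Whenever $A^i-f+e$ is a base of $K_i$, with $f\in A^i$ and $e\notin A^i$, add an arc of *type $i$*. It is $f\to e$ for $i=1$ and $e\to f$ for $i=2$.

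For a function $\varphi$ on the arcs, let $d^i(\varphi)$ be the sum of $\varphi(\text{arc})(\mathbf 1_e-\mathbf 1_f)$ over the arcs of type $i$. For small $\varphi\ge0$ we have $\mathbf 1_{B^i}+d^i(\varphi)\in P(N_i)$. At a vertex outside $Z_0$, the vectors $d^1(\varphi)$ and $d^2(\varphi)$ agree exactly when $\varphi$ satisfies flow conservation.

Vertex-disjoint directed cycles avoiding $Z_0$ thus give linearly independent directions in $Q_{Z_0}$. By Lemma 7, only $O(k)$ strong components have more than one vertex.

There are no loops, so every vertex outside $Z_0$ that is a coloop of neither matroid has an entering arc and a leaving arc. Hence only $O(k)$ strong components have no entering arc or no leaving arc. Add one vertex from each of these to $Z_0$, obtaining a set $Z$ of size $O(k)$.

Every arc now lies on a walk from $Z$ to $Z$. Summing such walks and scaling down gives a small $\varphi$ that is positive on every arc and conserved outside $Z$.

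Let $D_i$ be the image of the linear map $d^i$. The arcs of type $i$ form the fundamental-circuit graph of $K_i$, whose components are those of the matroid. So $\dim D_i=|U|-\kappa_i$, where $\kappa_i$ is the number of components of $K_i$.

Since $\varphi$ is strictly positive, we can perturb it to move both $d^1(\varphi)$ and $d^2(\varphi)$ by any small vector of $D_1\cap D_2$. By Lemma 7,
$$|U|-\kappa_1-\kappa_2\le\dim(D_1\cap D_2)\le\dim Q_Z=O(k).$$
So $\sum_K(|K|-2)\le O(k)$, where $K$ ranges over the components of both matroids. At most $2k$ components are singletons. The components of size at least three therefore have total size $O(k)$. ∎

To finish, take a base of each $K_i$. Keep the elements that, in each matroid, belong to the base or are parallel to an element of it. By (F1) this takes $\tilde O(n)$ queries, and by Lemma 8 it discards $O(k)$ elements.

On the kept elements, both matroids are explicitly known partition matroids. We solve their intersection without further queries and add the result to the output. The output has size at least $r'-O(k)\ge(1-\varepsilon)r$. The total cost is $\tilde O(n/\varepsilon^{3/2})$. ∎

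## 6. Augmenting paths: proof of Theorem 3

Let $G$ be the exchange graph. By (F1), one query tests whether a column has an in-neighbour, or an out-neighbour, in a given set of rows. The difficulty is that no such test is available for a row. Lemmas 9–11 below also hold with all arcs reversed.

Sources and sinks are found with $O(n)$ queries. It suffices to find any source–sink path, because $\tilde O(n)$ further queries put it in the form required by (F3). First trim it so that it contains one source and one sink. Then walk backwards, jumping from each column to its earliest in-neighbour on the path. Finally walk forwards, jumping from each column to its latest remaining out-neighbour.

### 6.1 Recycling arcs

**Lemma 9.** Let $K\subseteq V$ contain at most $\sigma$ rows, where $\sigma\ge1$. Under any sequence of column deletions, one can deterministically maintain, for each row of $K$, an undeleted out-neighbour in $K$ whenever one exists. The total cost is $\tilde O(|K|\sqrt\sigma)$ queries.

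*Proof.* Let $K$ have $a$ rows. Split its columns into groups of size $\lceil\sqrt\sigma\rceil$, with possibly one smaller group. It suffices to handle a group of $g$ columns with $\tilde O(g^2+a)$ queries.

Each row with an undeleted out-neighbour in the group is *assigned* to one, and keeps it until that column is deleted. The *load* of a column is its number of assigned rows.

Initially, and after each deletion, unmark all columns and assign the unassigned rows as follows. Repeatedly take a least-loaded unmarked column and search for an unassigned in-neighbour. Assign that row if there is one, and otherwise mark the column.

Each row thus goes to a least-loaded neighbour, and loads of undeleted columns never decrease. The cost is $O(g^2)$ plus $O(\log n)$ per assignment. We bound the number of assignments by adapting the analysis of greedy load balancing in [ANR95].

Fix an integer $\delta\ge1$. For the analysis only, grow a set $Y$ of columns, initially empty. Call a column *good* if it is undeleted and outside $Y$. Initially and after each deletion, apply the following rule as long as possible. If a set $T$ of rows, each having a good neighbour, has fewer than $|T|/\delta$ good neighbours in total, add those neighbours to $Y$. No row is used twice, so $|Y|\le a/\delta$ at the end.

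At any time, let $Z_j$ be the set of good columns of load at least $2\delta j$. Each column of $Z_{j+1}$ holds $2\delta$ rows that it received when its load was at least $2\delta j$. All good neighbours of these rows lie in $Z_j$. The rule does not apply to these rows, so $|Z_j|\ge2|Z_{j+1}|$.

Good columns therefore have load below $\gamma\delta$, where $\gamma=2(\lfloor\log_2g\rfloor+1)$. So at most $a/\delta$ columns ever reach load $\gamma\delta$. Summing over $\delta$, the final loads total $\tilde O(g+a)$. This total is the number of assignments. ∎

We maintain a set of *stored* arcs and a family of vertex sets called *cells*. Each cell has at most $\sigma$ rows, and each vertex is in at most $q$ cells. An arc has *length* $0$ if it is stored or lies inside a cell, and length $1$ otherwise. Write $d_U$ for the resulting distance in $G[U]$.

**Lemma 10 (search).** For $X\subseteq U$ and $R\ge1$, a shortest-path forest in $G[U]$ from $X$, up to distance $R$, can be found deterministically with $\tilde O(|U|(R+q\sqrt\sigma))$ queries.

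*Proof.* Apply Lemma 9 to $K\cap U$ for every cell $K$, deleting columns as they are reached. To close the reached set under arcs of length $0$, follow stored arcs, use Lemma 9 at rows, and use (F1) at columns. Over the whole search this costs $\tilde O(q|U|\sqrt\sigma)$.

To begin the next distance layer, find all unreached vertices with an arc from the reached set. This takes one query per column and $O(\log n)$ queries per vertex found. ∎

Taking $V$ as the only cell proves the deterministic part of Theorem 3.

The next lemma is standard group testing. The *list* of $v$ is $\{x\in X:d_U(x,v)\le R\}$.

**Lemma 11 (listing).** With $O(m\Lambda)$ searches one can compute a superset of every list. W.h.p., every list of size at most $m$ is found exactly, together with shortest paths from its members.

*Proof.* Search from random subsets of $X$ that contain each element independently with probability $1/(m+1)$. Report $x$ for $v$ if every search whose source set contains $x$ reaches $v$.

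Suppose the list of $v$ has at most $m$ members. For each $x\in X$, w.h.p. some source set contains $x$ and no other member of the list. That search decides whether $x$ is in the list, and gives a shortest path if it is. ∎

### 6.2 Constructing the cells

We adapt the pivot decomposition of [Fin18, JLS19], with random radii as in [CFR20]. The idea of stopping it at small blocks and traversing them implicitly appears in [ABGS26, HLMT26]. The streaming algorithm of [HLMT26] pays about $\sigma$ per vertex for blocks of size $\sigma$, which leads to the exponent $1/3$. Lemma 9 pays $\sqrt\sigma$, which leads to $1/4$.

Set
$$J=\lceil\sqrt{\log n}\,\rceil,\qquad s_0=2\hat r,\qquad h=s_0^{1/(2J)},\qquad s_i=s_0/h^i,\qquad\sigma=6s_J=O(\sqrt r),$$
$$D=2\lceil(4\Lambda\sqrt h)^{J+2}\rceil,\qquad\Delta=\lceil\Lambda^3hD\rceil,\qquad R_i=(3(J-i)+1)\Delta .$$
Then $h=n^{o(1)}$, and $D$ and $R_0$ are $n^{o(1)}r^{1/4}$.

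A *round* produces new stored arcs and new disjoint cells. Lengths are frozen while it runs. The only *class* at level $0$ is $V$. At each level $i=1,\dots,J$, do the following.

1. Make each row a *pivot* independently with probability $\min(1,\Lambda/s_i)$. Draw a uniform integer $\tau\in(R_i+\Delta,\,R_i+2\Delta]$.
2. In each level-$(i-1)$ class $U$, find and store shortest paths in $G[U]$ to and from its pivots, up to distance $R_{i-1}$. Use Lemma 11 with $m=\lceil13\Lambda h\rceil$.
3. For $v\in U$, let $\mathrm{In}(v)$ be the set of pivots $x\in U$ with $d_U(x,v)\le\tau$. Let $\mathrm{Out}(v)$ be the set of those with $d_U(v,x)\le\tau$. Discard $v$ if these sets meet. Partition the rest of $U$ into level-$i$ classes according to the pair $(\mathrm{In}(v),\mathrm{Out}(v))$.

Finally, as in [Coh97], give the rows independent uniform priorities in $[0,1]$. Draw a uniform $\tau\in\{1,\dots,\Delta\}$. In each level-$J$ class $U$, the *leader* of $v$ is the row $x\in U$ of least priority with $d_U(x,v)\le\tau$. Vertices with the same leader form a cell, and so do the vertices of $U$ with no leader.

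For a path $Q$ inside a level-$i$ class $U$, let $\mathrm{Near}_i(Q)$ be the set of rows of $U$ within $d_U$-distance $R_i$ to or from $Q$.

A path $Q$ inside a level-$(i-1)$ class is *bridged* if some level-$i$ pivot lies in $\mathrm{Out}(v)\cap\mathrm{In}(v')$ for some $v,v'\in Q$. Suppose $Q$ has length at most $D$. If it is bridged, stored arcs lead from its first vertex to its last, because $\tau+D\le R_{i-1}$. Otherwise none of its vertices is discarded. Its maximal subpaths inside single level-$i$ classes are then called its *children*.

**Lemma 12.** Fix a path $Q$ of length at most $D$ in a level-$(i-1)$ class $U$. W.h.p. over the level-$i$ pivots, either $Q$ is bridged, or the union of $\mathrm{Near}_i(Q')$ over its children $Q'$ has at most $6s_i$ rows.

*Proof.* Let $A$ be the set of rows $a\in U$ with $d_U(a,v)\le R_i$ for some $v\in Q$. Let $e(a)$ be the first such $v$. Say that $a$ *survives* if it shares a level-$i$ class with some such $v$.

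Take distinct $a,a'\in A$ with $e(a)$ no later than $e(a')$. One of them *eliminates* the other, in the following sense.

- Suppose $d_U(a,a')\le\tau$ and $a'$ is a pivot. If $a$ survives, then $a'\in\mathrm{Out}(a)=\mathrm{Out}(v)$ for some $v\in Q$. Also $a'\in\mathrm{In}(e(a'))$, so $Q$ is bridged.
- Suppose $d_U(a,a')>\tau$ and $a$ is a pivot. Then $a\notin\mathrm{In}(a')$. But $a\in\mathrm{In}(v)$ for every $v$ from $e(a)$ onwards, since $R_i+D\le\tau$. So $a'$ does not survive.

Counting pairs shows that at most $2s_i+1\le3s_i$ rows of $A$ have fewer than $s_i$ eliminators. W.h.p. every other row has an eliminator that is a pivot. So if $Q$ is not bridged, at most $3s_i$ rows survive.

The same holds for rows reachable from $Q$. Distances only increase when passing to a subclass, so the lemma follows. ∎

**Cost of a round.** Apply Lemma 12 to one-vertex paths. W.h.p. every undiscarded $v$ has $|\mathrm{Near}_i(v)|\le6s_i$. The rows of a cell with leader $x$ lie in $\mathrm{Near}_J(x)$, and a cell without a leader has no rows. So cells have at most $\sigma$ rows.

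By a Chernoff bound, w.h.p. a fixed set of $N$ rows contains at most
$$2\Lambda N/s_i+\Lambda\tag{3}$$
level-$i$ pivots. Taking $N=6s_{i-1}$ justifies the value of $m$ in item 2.

To find the leaders, apply Lemma 11 with $m=\Lambda$ and radius $\tau$ to the rows of priority at most $2^{-j}$, for each $j=0,\dots,\lceil\log_2n\rceil$. If $v$ has a leader, then w.h.p. one of its lists has between $1$ and $\Lambda$ members. Any reported list of that size is exact and contains the leader.

Classes at one level are disjoint. So when $q$ is polylogarithmic, Lemma 10 shows that a round costs $n^{1+o(1)}r^{1/4}$ queries.

**Lemma 13.** Fix a simple path $P$ of length at most $D$. With probability at least $1/2$, the arcs and cells produced by one round make the distance from its first vertex to its last at most $D/2$.

*Proof.* The only *piece* at level $0$ is $P$. The level-$i$ pieces are the children of the unbridged level-$(i-1)$ pieces.

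Call an arc $v\to v'$ of a level-$(i-1)$ piece *irregular* if, at level $i$, $\mathrm{In}(v)\not\subseteq\mathrm{In}(v')$ or $\mathrm{Out}(v')\not\subseteq\mathrm{Out}(v)$. Such an arc has length $1$, and some pivot is at distance exactly $\tau$ to $v$ or from $v'$. Given the pivots, only $O(\Lambda h)$ values of $\tau$ have this effect. So the probability of any irregular arc at any level is $O(JD\Lambda h/\Delta)=o(1)$. Assume there is none.

Along an unbridged piece $Q$ at level $i-1$, the set $\mathrm{In}$ now only grows and $\mathrm{Out}$ only shrinks. So its children lie in distinct classes, and their sets $\mathrm{Near}_i$ are disjoint. The number of children is at most one plus the number of pivots in $\mathrm{Near}_{i-1}(Q)$.

Let $\nu_i$ be the number of level-$i$ pieces, and let $\mu_i$ be the sum of $|\mathrm{Near}_i(Q)|$ over them. Put $\nu_{-1}=1$. Lemma 12 and (3) give, w.h.p.,
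$$\mu_i\le6s_i\nu_{i-1},\qquad\nu_i\le2\Lambda\nu_{i-1}+2\Lambda\mu_{i-1}/s_i\le2\Lambda\nu_{i-1}+12\Lambda h\,\nu_{i-2}.$$
By induction, $\nu_i\le(4\Lambda\sqrt h)^{i+1}$.

It remains to count changes of leader along the level-$J$ pieces. We use the standard fact that, along any fixed increasing sequence of sets of rows, the least-priority row changes at most $1+\ln n$ times in expectation.

First consider an arc $v\to v'$ of such a piece. Suppose the leader of $v$ is not within distance $\tau$ to $v'$. Then the arc has length $1$, and the leader of $v$ changes between radii $\tau-1$ and $\tau$. This has probability $O(\log n)/\Delta$. So with probability $1-o(1)$ it happens on no arc.

In that case, the leader of each vertex is the least-priority row within distance $\tau$ to the prefix of its piece ending there. These sets of rows increase along the piece. By Markov's inequality, with probability at least $3/4-o(1)$ the level-$J$ pieces split into at most $\Lambda\nu_J$ subpaths, each inside a cell.

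Now $P$ is a concatenation of bridged pieces and subpaths inside cells. Each part can be traversed at length $0$, and consecutive parts are joined by one arc. The number of parts is at most $(J+\Lambda)(4\Lambda\sqrt h)^{J+1}\le D/2$. ∎

### 6.3 Completing the proof

Start with no stored arcs and no cells. An *epoch* runs $\Lambda$ independent rounds with the same lengths, and then adds all their arcs and cells.

By Lemma 13, w.h.p. an epoch reduces every distance that is at most $D$ to at most $D/2$. A finite distance $\ell$ therefore becomes at most $\lceil\ell/D\rceil D/2\le(\ell+D)/2$.

After $O(\log n)$ epochs, all finite distances are at most $D$. Throughout, $q=O(\Lambda\log n)$. One search of radius $D$ from the sources then finds a path to a sink if one exists. The total cost is $n^{1+o(1)}r^{1/4}$. This proves Theorem 3, and with it Theorem 1. ∎

It remains open whether independence queries can match the $\tilde O(n\sqrt r)$ bound known for rank queries [CLSSW19].

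## References

- [ABGS26] V. Ashvinkumar, A. Bernstein, M. Probst Gutenberg, T. Saranurak. Work on parallel reachability and shortest paths, 2026, as described in [HLMT26].
- [AJJST22] S. Assadi, A. Jambulapati, Y. Jin, A. Sidford, K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.
- [ANR95] Y. Azar, J. Naor, R. Rom. The competitiveness of on-line assignments. J. Algorithms, 1995.
- [BBMN21] J. Blikstad, J. van den Brand, S. Mukhopadhyay, D. Nanongkai. Breaking the quadratic barrier for matroid intersection. STOC 2021.
- [Bli21] J. Blikstad. Breaking $O(nr)$ for matroid intersection. ICALP 2021.
- [BT25] J. Blikstad, T.-W. Tu. Efficient matroid intersection via a batch-update auction algorithm. SOSA 2025.
- [CFR20] N. Cao, J. Fineman, K. Russell. Efficient construction of directed hopsets and parallel approximate shortest paths. STOC 2020.
- [CLSSW19] D. Chakrabarty, Y. T. Lee, A. Sidford, S. Singla, S. C. Wong. Faster matroid intersection. FOCS 2019.
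- [Coh97] E. Cohen. Size-estimation framework with applications to transitive closure and reachability. JCSS, 1997.
- [Cun86] W. Cunningham. Improved bounds for matroid partition and intersection algorithms. SIAM J. Comput., 1986.
- [Edm70] J. Edmonds. Submodular functions, matroids, and certain polyhedra. 1970.
- [EN26] A. Ene, H. L. Nguyen. A faster scaling algorithm for maximum weight matroid intersection. arXiv:2611.15822.
- [Fin18] J. Fineman. Nearly work-efficient parallel algorithm for digraph reachability. STOC 2018.
- [FM12] A. Frank, Z. Miklós. Simple push-relabel algorithms for matroids and submodular flows. Japan J. Indust. Appl. Math., 2012.
- [Fra81] A. Frank. A weighted matroid intersection algorithm. J. Algorithms, 1981.
- [HK26] C.-C. Huang, Y. Kobayashi. Auction-based algorithms for matroid intersection: near-linear query complexity and constant-pass semi-streaming. arXiv:2609.38685.
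- [HLMT26] G. Hoppenworth, G. Z. Li, S. Mahabadi, J. Tarnawski. Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061.
- [JLS19] A. Jambulapati, Y. P. Liu, A. Sidford. Parallel reachability in almost linear work and square root depth. FOCS 2019.
- [KS81] R. Karp, M. Sipser. Maximum matchings in sparse random graphs. FOCS 1981.
- [MVV87] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
- [Ngu19] H. L. Nguyen. A note on Cunningham's algorithm for matroid intersection. 2019.
- [NSV94] H. Narayanan, H. Saran, V. Vazirani. Randomized parallel algorithms for matroid union and intersection, with applications to arborescences and edge-disjoint spanning trees. SIAM J. Comput., 1994.
- [Qua24] K. Quanrud. Adaptive sparsification for matroid intersection. ICALP 2024.
- [She17] J. Sherman. Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow. STOC 2017.
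- [Ter23] T. Terao. Faster matroid partition algorithms. ICALP 2023; arXiv:2303.05920.
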